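\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ha}{\mathcal H}
\newcommand{\FF}{\mathbf F}
\newcommand{\EE}{\mathbf E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
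\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Infinitely many anisotropic minimal hypersurfaces]{Infinitely many anisotropic minimal hypersurfaces in every closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every even elliptic integrand on a closed Riemannian manifold of dimension $n+1\ge3$ has infinitely many closed embedded critical hypersurfaces. Their singular sets are $\Ha^{n-2}$-negligible if $n\ge3$ and finite if $n=2$. The integrand need not be generic or close to the area. For the area itself, this extends Song's solution of Yau's conjecture to all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Almgren, Pitts \cite{P} and Schoen--Simon \cite{SS}, every closed Riemannian manifold of dimension $n+1\ge3$ contains a closed minimal hypersurface. Yau \cite{Y} conjectured that a closed $3$-manifold always contains infinitely many. For $3\le n+1\le7$, Marques--Neves \cite{MN} proved this when any two minimal hypersurfaces intersect, and Song \cite{So} proved it for all metrics. In higher dimensions, where singularities appear, Li \cite{Li} obtained the conclusion for generic metrics.

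Much less is known for an anisotropic energy $\FF(\Sigma)=\int_\Sigma F(x,\nu)\,d\Ha^n$, which has no monotonicity formula. Allard \cite{A83} conjectured that a closed critical hypersurface always exists. De Philippis--De Rosa \cite{DD} constructed one in dimension three, smooth except possibly at one point. De Philippis--De Rosa--Li \cite{DDL} removed that point and treated all dimensions, with an $\Ha^{n-2}$-negligible singular set. Jiao--Zou \cite{JZ} added an index bound in dimension three. The last two results rely on density bounds coming from nested sweepouts, which are confined to one-parameter families.

With several parameters, regularity is known in two cases. In dimension three it holds away from finitely many points, which De Rosa--Halavati--Wang \cite{DHW} remove under pinching assumptions. In dimensions three to six, De Rosa--Halavati \cite{DH} prove it for integrands close to the area. They also construct equidistributed sequences of critical hypersurfaces, but the integrand varies along the sequence.

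Our main result is the analogue of Song's theorem for every integrand and in every dimension.

\begin{Theorem}\label{t:main}
Let $M$ be a smooth closed connected Riemannian manifold of dimension $n+1\ge3$, and let $F$ be a smooth even elliptic integrand. Then $M$ contains infinitely many connected, smooth, embedded $F$-minimal hypersurfaces $\Sigma$, with pairwise different closures, such that:
\begin{itemize}
\item[(a)] $\Sigma$ has finite area and is $\FF$-stationary in $M$ as a varifold;
\item[(b)] $\overline\Sigma\setminus\Sigma$ is $\Ha^{n-2}$-negligible if $n\ge3$, and finite if $n=2$;
\item[(c)] $\Sigma$ is stable in a punctured neighborhood of each point of $M$.
\end{itemize}
\end{Theorem}

For $n\ge3$, (b) is the regularity known for minimizers \cite{SSA} and for the single hypersurface of \cite{DDL}. In two situations it can be improved. To our knowledge the first was previously available only for generic metrics.

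\begin{Corollary}\label{c:main}
\begin{itemize}
\item[(i)] Every closed Riemannian manifold of dimension $n+1\ge8$ contains infinitely many closed embedded minimal hypersurfaces with singular sets of Hausdorff dimension at most $n-7$.
\item[(ii)] Let $n=2$, and let $\Psi(x,\nu)$ be the restriction of $D^2_\nu F(x,\nu)$ to $\nu^\perp$. If $\max_{|\nu|=1}\lambda_{\max}\Psi(x,\nu)<8\min_{|\nu|=1}\lambda_{\min}\Psi(x,\nu)$ for every $x$, then $M$ contains infinitely many smooth closed embedded $F$-minimal surfaces.
\end{itemize}
\end{Corollary}

For $n=2$ and a general integrand we do not remove the finitely many singular points. In this respect Theorem \ref{t:main} falls short of the expected statement.

The proof includes a multiparameter min-max theorem without restrictions on $F$ or $n$. The widths $\omega_k(M)$ are defined in Section \ref{s:minmax} through families of $BV$ functions. We do not need to compare them with those of \cite{DH}.

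\begin{Theorem}\label{t:width}
Let $M$ and $F$ be as above and let $k\ge1$. Then $0<\omega_k(M)=\sum_im_i\FF(\Gamma_i)$, where the $m_i$ are positive integers and the $\Gamma_i$ are at most countably many disjoint connected hypersurfaces satisfying {\rm(a)--(c)}. Their union is an embedded hypersurface satisfying {\rm(b)}, with at most $k$ singular points if $n=2$.
\end{Theorem}

\medskip

{\bf Strategy of the proof.} We follow the outline of \cite{So}. If there were only finitely many critical hypersurfaces, one could cut $M$ down to a core in which any two of them intersect. A confined min-max in the core would then give an arithmetically impossible sequence of widths. The tools used in \cite{So} are unavailable here, and we substitute the following ones.
\begin{itemize}
\item The compactness theorems for stable hypersurfaces in \cite{A83,DDL} assume uniform density bounds. Theorem \ref{t:comp} needs only a uniform bound on the total area. It uses the tilt inequality of \cite{SS,A83} and the De Giorgi iteration that Bellettini \cite{B} introduced for the area. The new point is that the iteration can be started without counting sheets.
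\item We keep the combinatorial argument of Almgren--Pitts \cite{P}, but we use no replacements. A small penalization, in the spirit of Ekeland's principle and of \cite{CL}, yields local minimizers converging to the min-max limit itself.
\item Singular hypersurfaces might touch at singular points. For the area this is excluded by \cite{S87,I}. Proposition \ref{p:sep} is the anisotropic substitute we need. It compares the speed of a family of minimizers with the volume they sweep. A related use of the distance between sheets appears in \cite{DHW}.
\item We attach no cylindrical ends to the singular boundary of the core. Instead, each boundary component carries a discrete label, which records the number of sheets that Song's cylinder would contain.
\end{itemize}

\section{Preliminaries}

\subsection{Notation}
Geodesic balls are denoted by $B_r(x)$, Euclidean balls centered at $0$ by $\B_r$, and volume by $|\cdot|$. Hypersurfaces are smooth, embedded and without boundary, but they need not be closed subsets. We write $\nu$ for a unit normal, $A$ for the second fundamental form, and $\Sing\Sigma:=\overline\Sigma\setminus\Sigma$. We set $\N=\{0,1,\dots\}$.

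A compact set is \emph{small} if it is the union of a finite set and an $\Ha^{n-2}$-negligible set. A small set is $\Ha^s$-negligible for all $s>n-2$. Hence it does not disconnect a connected hypersurface or open set, and curves can be perturbed to avoid it.

\subsection{Integrands}
An \emph{even elliptic integrand} is a function $F:TM\to[0,\infty)$ which is even and one-homogeneous on the fibers, smooth and positive away from the zero section, and such that $\Psi:=D^2_\nu F(x,\nu)$ is positive definite on $\nu^\perp$. In a chart we absorb the metric into $F$ and use the Euclidean structure. The first variation along a vector field $Y$ is then
\begin{equation}\label{e:first}
\int\big(F\Div Y-\nu\cdot DY\,D_\nu F+D_xF\cdot Y\big),
\end{equation}
and the anisotropic mean curvature is $H_F=\tr(\Psi A)+\sum_i\partial_{x_i}\partial_{\nu_i}F$. A hypersurface is \emph{$F$-minimal} if $H_F=0$.

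Let $\Sigma$ be two-sided with $H_F+f=0$, where $f$ is a smooth function. Both on $M$ and in charts, the linearization of $H_F+f$ under a normal displacement $\phi\nu$ is $-\cJ\phi$, where
\begin{equation}\label{e:jac}
\cJ=L+q,\qquad L=\Div_\Sigma(\Psi\nabla\,\cdot\,),\qquad|q-\tr(A\Psi A)|\le C(1+|A|);
\end{equation}
see \cite[Section 1.5]{A83}. The second variation of $\FF(\partial K)+\int_Kf$ at $\partial K=\Sigma$ is $\cQ(\phi)=\int_\Sigma\langle\Psi\nabla\phi,\nabla\phi\rangle-q\phi^2$. Since $q\ge c|A|^2-C$, a bound $\cQ(\phi)\ge-C\int\phi^2$ implies
\begin{equation}\label{e:stab}
\int_\Sigma|A|^2\phi^2\le C\int_\Sigma\big(|\nabla\phi|^2+\phi^2\big)\qquad\text{for all }\phi\in\mathrm{Lip}_c(\Sigma).
\end{equation}
Stability always refers to variations with compact support in $\Sigma$.

\subsection{Stable hypersurfaces}
\begin{Definition}
A \emph{system} is an $F$-minimal hypersurface of $M$ with finite area and small singular set. We denote by $\cM$ the set of nonempty connected systems satisfying (a) and (c) of Theorem \ref{t:main}, identifying those with the same closure.
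\end{Definition}

Let $\Sigma$ be a hypersurface of finite area in an open set $U$. We say that $\Sing\Sigma$ has \emph{zero capacity in $U$} if for each compact $D\subset U$ there are $\psi_i\in\mathrm{Lip}_c(\Sigma;[0,1])$ with $\psi_i\to1$ a.e.\ on $\Sigma\cap D$ and $\int_{\Sigma\cap D}|\nabla\psi_i|^2\to0$. By the usual covering argument, this holds if $\Ha^{n-2}(U\cap\Sing\Sigma)=0$ and $\Ha^n(\Sigma\cap B_r)\le Cr^n$ locally in $U$.

\begin{Lemma}\label{l:sob}
Assume \eqref{e:stab}, and that $\Sing\Sigma$ has zero capacity in $U$. Then every bounded, locally Lipschitz $\phi$ on $\Sigma$ that vanishes outside a compact subset of $U$ satisfies
\[
\|\phi\|_{L^{2n/(n-1)}}^2\le C\|\phi\|_{L^2}\big(\|\nabla\phi\|_{L^2}+\|\phi\|_{L^2}\big).
\]
Moreover $\Ha^n(\Sigma\cap B_r(x))\ge cr^n$ if $x\in\overline\Sigma$, $r\le1$ and $B_r(x)\subset U$. The constants depend only on $M$ and on the constant in \eqref{e:stab}.
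\end{Lemma}

\begin{proof}
Apply the classical Michael--Simon inequality \cite[\S18]{Si} to $(\phi\psi_i)^2$. The isotropic mean curvature is at most $C(1+|A|)$, so the Cauchy--Schwarz inequality and \eqref{e:stab} give the first claim as $i\to\infty$. With a radial cutoff, the ratio $\theta(r)=r^{-n}\Ha^n(\Sigma\cap B_r(x))$ satisfies $\theta(r/2)\le C\theta(r)^{n/(n-1)}$. If $\theta(r)$ were small, then $\theta(2^{-j}r)\to0$, which is impossible for $x\in\Sigma$. Points of $\overline\Sigma$ are handled by approximation.
\end{proof}

The next two statements are proved in Section \ref{s:tech}.

\begin{Theorem}\label{t:comp}
Let $F_j\to F$ smoothly over an open set $U$. Let $\Sigma_j\subset U$ be two-sided $F_j$-minimal hypersurfaces with $\sup_j\Ha^n(\Sigma_j)<\infty$ and $\cQ(\phi)\ge-\eps_j\int\phi^2$, where $\eps_j\to0$. Assume that each $U\cap\Sing\Sigma_j$ is $\Ha^{n-2}$-negligible and has zero capacity.

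Then a subsequence converges as varifolds to a stable $F$-minimal hypersurface $\Sigma$ with a locally constant integer multiplicity. The convergence is smooth near each point of $\Sigma$, we have $\Ha^{n-2}(U\cap\Sing\Sigma)=0$, and $\int_{\Sigma\cap D}|A|^2<\infty$ for each compact $D\subset U$.
\end{Theorem}

\begin{Lemma}\label{l:stat}
A system $\Gamma$ is $\FF$-stationary in $M$ in each of the following cases:
\begin{itemize}
\item[(i)] $\Ha^n(\Gamma\cap B_r)\le Cr^n$ for all balls;
\item[(ii)] there is a finite set such that $\int_{\Gamma\cap D}|A|<\infty$ for each compact $D$ avoiding it.
\end{itemize}
\end{Lemma}

\subsection{Chambers}
Let $S$ be a system with finitely many components, possibly empty. A \emph{chamber} is a component $\Om$ of $M\setminus\overline S$. Add to $\Om$ one copy of $x\in S$ for each local side of $S$ at $x$ that lies in $\Om$. This gives a smooth manifold with boundary $\hat\Om$, in general noncompact. The components of $\partial\hat\Om$ are the \emph{faces} of $\Om$.

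Each face is a \emph{side} of a component $\Gamma$ of $S$, that is, a component of its unit normal bundle. Its energy is
\[
a(\Gamma):=\begin{cases}\FF(\Gamma)&\text{if $\Gamma$ is two-sided,}\\2\FF(\Gamma)&\text{if $\Gamma$ is one-sided.}\end{cases}
\]
Throughout, we freely remove small sets from systems.

A connected system $\Gamma$ is \emph{inside} $\Om$ if $\Gamma\subset\Om$. The components of $\Om\setminus\overline\Gamma$ are then chambers, obtained by \emph{cutting}. Each has a side of $\Gamma$ among its faces, and each face of $\Om$ belongs to exactly one of them.

Let $d_\Sigma$ be the length distance in $\hat\Om$ from a face $\Sigma$. Since curves can avoid $\Sing S$,
\begin{equation}\label{e:dist}
\dist(x,\partial\Om)=\min_\Sigma d_\Sigma(x)\qquad\text{for }x\in\Om.
\end{equation}
For a set $K\subset\Om$ of finite perimeter in $\Om$ we put, using traces on the faces,
\[
P_\Sigma(K):=\FF(\Om\cap\partial^*K)+\int_\Sigma(1-\ind_K)F+\sum_{\Sigma'\ne\Sigma}\int_{\Sigma'}\ind_KF .
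\]
This functional is lower semicontinuous in $L^1$. It is also submodular, that is, $P_\Sigma(K\cup K')+P_\Sigma(K\cap K')\le P_\Sigma(K)+P_\Sigma(K')$. Local minimality always refers to the $L^1$ distance.

\begin{Definition}
A face $\Sigma$ is \emph{contracting} if $\emptyset$ is a local minimizer of $P_\Sigma$, that is, $P_\Sigma(K)\ge\FF(\Sigma)$ whenever $|K|$ is small.
\end{Definition}

The following strong maximum principle is also proved in Section \ref{s:tech}.

\begin{Proposition}\label{p:sep}
Let $\Sigma$, a side of $\Gamma$, be a contracting face of $\Om$. Then:
\begin{itemize}
\item[(i)] $d_\Sigma$ has a positive lower bound on the other faces;
\item[(ii)] $\Ha^n(\Gamma\cap B_r)\le Cr^n$ for all balls;
\item[(iii)] if $\Sigma$ is also a face of $\Om'$, and one of $\Om,\Om'$ is obtained from the other by successive cuts, then $\Sigma$ is contracting in $\Om'$.
\end{itemize}
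\end{Proposition}

\subsection{States and regularity for minimizers}
Let $\Om$ have faces $\Sigma_i$. A \emph{label} $\ell$ assigns to each face a pair $\ell_i=(j_i,s_i)\in\N\times\{\pm1\}$. We write $(j,s)\le(j',s')$ if $j<j'$ or the two pairs are equal, and we order labels componentwise. The label $-\ell$ is obtained by reversing all the signs $s_i$.

A \emph{state} is a pair $(u,\ell)$ with $u\in BV(\Om;[-1,1])$. Its energy measure on $\hat\Om$, its energy and its \emph{impurity} are
\begin{gather*}
e(u,\ell):=\tfrac12F(x,Du)+\sum_i\big(\tfrac12|u-s_i|+j_i\big)F(x,\nu)\,\Ha^n|_{\Sigma_i},\\
\EE(u,\ell):=e(u,\ell)(\hat\Om),\qquad I(u):=\int_\Om(1-|u|).
\end{gather*}
We denote by $\mu(u)$ the restriction of $e(u,\ell)$ to $\Om$. The measure $e(u,\ell)$ has the following properties.
\begin{itemize}
\item It is nondecreasing in $\ell$, convex in $u$, and equal to $e(-u,-\ell)$.
\item It is Lipschitz in total variation for the norm $\|u\|:=\|u\|_\infty+|Du|(\Om)$.
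\item Its integral against a nonnegative continuous function is $L^1$-lower semicontinuous in $u$. To see this, extend $u$ locally by $s_i$ across $\Sigma_i$.
\end{itemize}
Note that $P_\Sigma(K)=\EE(2\ind_K-1,\ell)$ for the label equal to $(0,1)$ on $\Sigma$ and to $(0,-1)$ elsewhere.

Choose $f_l\in C_c^\infty(\Om)$ spanning a dense subspace of $C_0(\Om)$, with $\sum\|f_l\|_{C^0}^2\le1$ and $\sum\|f_l\|_{C^m}^2<\infty$ for all $m$. For a signed measure $e$ let $\|e\|_*^2:=\sum_l(\int f_l\,de)^2$. This seminorm is bounded by the total variation. It metrizes vague convergence in $\Om$ for positive measures of bounded mass.

Fix $\Lambda\ge1$, $0\le\kappa\le1/(12\Lambda)$, and a measure $\mu'$ on $\Om$ of mass at most $\Lambda$. Set
\[
G(e):=e(\hat\Om)+\kappa\|e-\mu'\|_*^2,\qquad G(u):=G(e(u,\ell)).
\]
If $e(\hat\Om)\le2\Lambda$, then
\begin{equation}\label{e:exp}
G(e')=G(e)+\int(1+w)\,d(e'-e)+\kappa\|e'-e\|_*^2,
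\end{equation}
where $w:=2\kappa\sum_l\big(\int f_l\,d(e-\mu')\big)f_l$. We have $|w|\le\frac12$ and $\|w\|_{C^m}\le C_m\kappa$, and $w$ vanishes to infinite order on the faces. Hence, for energies up to $2\Lambda$, $G$ is nondecreasing in $e$, and convex and lower semicontinuous in $u$.

Let $U\subset\hat\Om$ be open. We say that $u$ is a \emph{local minimizer in $U$} of a functional if $|u|=1$ in $U$, and $u$ minimizes among the $L^1$-close $u'$ with $|u'|=1$ in $U$ and $u'=u$ outside $U$.

We use the following known result. The regularity is in \cite{Bo,DS}, and the size of the singular set follows from \cite{SSA} by the standard blow-up argument.

\begin{Theorem}\label{t:almost}
Let $E$ have finite perimeter. Suppose that $\FF(D\cap\partial^*E)\le(1+C_0r)\FF(D\cap\partial^*E')$ whenever $E\Delta E'$ lies in a compact set $D$ of diameter $r\le r_0$. Then $\partial E$ is a $C^{1,\beta}$ hypersurface, for some $\beta>0$, outside a closed $\Ha^{n-2}$-negligible set. If $E_j\to E$ satisfy the same assumption, then near each regular point of $\partial E$ the $\partial E_j$ are single graphs converging in $C^1$.
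\end{Theorem}

\begin{Theorem}\label{t:reg}
Let $f\in C^\infty(\hat\Om)$ be bounded, with $s_if\le0$ on each $\Sigma_i$. Let $\EE(u,\ell)\le2\Lambda$, and let $u$ be a local minimizer in $U$ of $G(u)+\frac12\int fu$. Then there are a relatively closed $\Ha^{n-2}$-negligible set $Z\subset U$ and a hypersurface $T\subset\Om\cap U\setminus Z$, closed in $U\setminus Z$, such that:
\begin{itemize}
\item[(i)] $u$ changes sign across $T$, is locally constant on $U\setminus(T\cup Z)$, and equals $s_i$ at the points of $\Sigma_i\cap U\setminus Z$ where $f\ne0$;
\item[(ii)] $\Ha^n(T\cap B_r)\le Cr^n$ locally in $U$, with $C$ depending on $u$;
\item[(iii)] for the integrand $(1+w)F$ and the outer normal of $\{u=1\}$, $T$ has mean curvature $-f$ and satisfies $\cQ(\phi)\ge-C\kappa\int\phi^2$, with $C$ independent of $u$ and $\kappa$.
\end{itemize}
\end{Theorem}

\begin{proof}
Work in a chart. Near a point of $\Sigma_i$, let $O$ be the half of the chart beyond the face, extend $w$ by zero, and put $E=O\cup\{u=s_i\}$. Near an interior point take $O=\emptyset$ and $E=\{u=1\}$.

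Let $E\Delta E'\subset D$, with $D$ compact of small diameter $r$. Let $p,p'$ be the $(1+w)F$-energies of $\partial^*E,\partial^*E'$ in $D$. The set $E'\cup O$ is an admissible competitor. Since $\partial O$ is smooth, the divergence theorem shows that its energy exceeds that of $E'$ by at most $C|O\setminus E'|$. Moreover $|O\setminus E'|\le|E\Delta E'|\le Cr(p+p')$. So \eqref{e:exp} gives
\[
p\le p'+Cr(p+p')+C(p+p')^2 .
\]
As $p\to0$ locally uniformly when $r\to0$, the choice $E'=E\setminus B_r$ yields (ii). Then $p\le(1+Cr)p'$, and Theorem \ref{t:almost} applies. Let $Z$ be the singular set and $T$ the regular part in $\Om$.

Along a smooth deformation, the last term of \eqref{e:exp} is of second order. This gives the equation in (iii), and hence the smoothness of $T$. At a regular point on a face, $\partial E$ is a $C^1$ graph over the face and a weak supersolution of the equation. The face is a subsolution, because $s_if\le0$ there. By the weak Harnack inequality the two coincide nearby, and $f=0$ there. This proves (i).

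Finally, the derivative of $\int f_l\,de$ along $\phi\nu$ is at most $C\|f_l\|_{C^1}\int|\phi|$, since the mean curvature of $T$ is bounded. The second derivative of the last term of \eqref{e:exp} is therefore at most $C\kappa\int\phi^2$, which completes (iii).
\end{proof}

\subsection{Sweepouts}
\begin{Definition}
A \emph{$k$-sweepout} of $\Om$ is a triple $\Phi=(X,u,\ell)$ such that:
\begin{itemize}
\item[(so1)] $X$ is a finite simplicial complex of dimension at most $k$ with a free simplicial involution $x\mapsto-x$, and the class $\lambda\in H^1(X/\pm;\Z_2)$ of the double cover satisfies $\lambda^k\ne0$;
\item[(so2)] $x\mapsto u_x\in BV(\Om;[-1,1])$ is odd and continuous for $\|\cdot\|$;
\item[(so3)] $x\mapsto\ell_x$ is odd and constant on open simplices, and $\ell_x\le\ell_y$ whenever $y$ lies in the closure of the open simplex containing $x$.
\end{itemize}
We set $\EE(\Phi):=\sup_x\EE(u_x,\ell_x)$ and $I(\Phi):=\sup_xI(u_x)$.
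\end{Definition}

Subdividing $X$ equivariantly preserves these conditions. We shall use the standard cup product argument in the following form.
\begin{itemize}
\item[(LS)] Let $Y$ be an invariant subcomplex in a $(k+1)$-sweepout, and suppose that there is an odd continuous map $X\setminus Y\to\{\pm1\}$. Then the restriction to the $k$-skeleton of $Y$ is a $k$-sweepout.
\end{itemize}
Indeed $\lambda$ vanishes off $Y$, so $\lambda^k$ cannot vanish on $Y$, nor on its $k$-skeleton.

\section{Min-max construction}\label{s:minmax}

The widths of a chamber $\Om$ are
\[
\omega_k(\Om):=\lim_{\eta\downarrow0}\ \inf\{\EE(\Phi):\Phi\text{ is a $k$-sweepout with }I(\Phi)\le\eta\}.
\]
Let $\alpha$ be the largest energy of a face, with $\alpha=0$ if $\Om=M$. The following estimates are our version of those in \cite{So}. The sublinear term goes back to Gromov and Guth \cite{Gu}.

\begin{Proposition}\label{p:growth}
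For $k\ge1$ we have $\omega_{k+1}\ge\omega_k+\alpha$ and $\omega_k\le k\alpha+Ck^{1/(n+1)}$.
\end{Proposition}

\begin{proof}
If there are no faces, the first inequality follows from (LS) with $Y=X$. Otherwise let $\FF(\Sigma_1)=\alpha$. In a $(k+1)$-sweepout, $Y=\{j_1\ge1\}$ is a subcomplex, and $s_1$ is continuous on its complement. Apply (LS) and lower $j_1$ by one. This lowers the energy by $\alpha$.

For the upper bound, triangulate $M$ and let $\pi:M\to\R^{n+1}$ be affine and injective on each simplex. Let $X$ be the unit sphere in a $(k+1)$-dimensional space of polynomials of degree at most $d\le Ck^{1/(n+1)}$. Put $u_p=\tanh(p\circ\pi/\eps)$. By the coarea and Crofton formulas, $|Du_p|(M)\le Cd$. By Dini's theorem, $I(u_p)\to0$ uniformly in $p$ as $\eps\to0$.

Choose linear functionals $\xi_{i,j}$, $0\le j\le k$, any $k+1$ of which are independent. Let $j_i(p)$ be the least $j$ with $\xi_{i,j}(p)\ne0$, and let $s_i(p)$ be the sign of this number. Then (so3) holds for a triangulation adapted to the hyperplanes $\{\xi_{i,j}=0\}$, and $\sum_ij_i\le k$. Hence the energy is at most $Cd+\sum_i\FF(\Sigma_i)+k\alpha$.
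\end{proof}

For the rest of this section, \emph{suppose that $\cM$ is finite}. Consider the chambers, of systems with components in $\cM$, all of whose faces are contracting. There are finitely many, and $M$ is one of them. A \emph{core} is one that is minimal under inclusion. We fix a core $N$.

\begin{Lemma}\label{l:trivial}
Let $\Om$ be $N$, or a chamber obtained from $N$ by cuts along elements of $\cM$. If $\Sigma$ is a face of $\Om$, then every local minimizer of $P_\Sigma$ is $\emptyset$ or $\Om$.
\end{Lemma}

\begin{proof}
Let $K$ be another local minimizer. Apply Theorem \ref{t:reg} with $\kappa=0$, $f=0$ and $U=\hat\Om$. Then $T\ne\emptyset$, and a component $\Gamma$ of $T$ is a stable two-sided system inside $\Om$.

Let $\Gamma_+$ be either side of $\Gamma$, and let $\Om'$ be the component of $\Om\setminus\overline\Gamma$ having it as a face. If $K'\subset\Om'$ has small volume, then
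\[
0\le P_\Sigma(K\Delta K')-P_\Sigma(K)\le P_{\Gamma_+}(K')-\FF(\Gamma_+).
\]
To check the second inequality, let $\tau_\pm\in\{0,1\}$ be the traces of $\ind_{K'}$ on the two sides of $\Gamma$. The jump of $\ind_{K\Delta K'}$ across $\Gamma$ is at most $1-\tau_++\tau_-$. Away from $\Gamma$, the energy increases at most by that of $K'$.

Thus both sides of $\Gamma$ are contracting. By Proposition \ref{p:sep}(ii) and Lemma \ref{l:stat}(i), $\Gamma\in\cM$. By Proposition \ref{p:sep}(iii), the components of $N\setminus\overline\Gamma$ have only contracting faces. This contradicts the minimality of $N$.
\end{proof}

\begin{Proposition}\label{p:core}
No two elements of $\cM$ inside $N$ are disjoint, and each $\Gamma\in\cM$ inside $N$ satisfies $a(\Gamma)>\alpha$, where $\alpha$ refers to $N$.
\end{Proposition}

\begin{proof}
Let $\Om$ be as in Lemma \ref{l:trivial}, and let $\Sigma$ be a face that is not contracting. Then $\emptyset$ does not minimize $P_\Sigma$, so $\Om$ does, and
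\begin{equation}\label{e:big}
\FF(\Sigma)=P_\Sigma(\emptyset)>P_\Sigma(\Om)=\sum_{\Sigma'\ne\Sigma}\FF(\Sigma').
\end{equation}
In particular $\Om$ has at most one such face.

Let $\Gamma\in\cM$ be inside $N$. By minimality, each component of $N\setminus\overline\Gamma$ has a noncontracting face, which must be a side of $\Gamma$. By \eqref{e:big}, that component cannot also contain a second side of $\Gamma$, which would have the same energy. So no side of $\Gamma$ is contracting. Applying \eqref{e:big} to the component containing the largest face of $N$ gives $a(\Gamma)>\alpha$.

If $\Gamma_1,\Gamma_2$ were disjoint, cutting along both would give a chamber with a side of each. By Proposition \ref{p:sep}(iii) it would have two noncontracting faces.
\end{proof}

The main step of the paper is the following.

\begin{Theorem}\label{t:core}
Assume that $\cM$ is finite and let $N$ be a core. For each $k\ge1$, either $\omega_k(N)=0$, or $\omega_k(N)$ is an integer multiple of $a(\Gamma)$ for some $\Gamma\in\cM$ inside $N$. If $N=M$, then $\omega_k<\omega_{k+1}$.
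\end{Theorem}

We first deduce the results of the introduction from it, by the counting arguments of \cite{MN,So}.

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that $\cM$ is finite. The widths of a core $N$ are strictly increasing, by Theorem \ref{t:core} or Proposition \ref{p:growth}. So some elements of $\cM$ lie inside $N$. Let $a_1,\dots,a_m$ be the corresponding numbers $a(\Gamma)$. All the widths belong to $\bigcup_ia_i\N$.

If $N=M$, this gives $k\le C(1+\omega_k)$, contrary to Proposition \ref{p:growth}.

Otherwise $0<\alpha<a:=\min a_i$. Choose $b\in(\alpha,a)$ and put $\eps=(a-b)/2$. The linear flow on the torus $\prod_i\R/a_i\Z$ is uniformly recurrent. So every sufficiently long interval contains a point $t$ within distance $\eps$ of each $a_i\Z$, and then $(t+\eps,t+\eps+b)$ contains no width. Hence, for some $T$, every interval of length $T$ contains an open interval of length $b$ free of widths.

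The interval $[\omega_1,\omega_k]$ contains at least $(k-1)\alpha/T-1$ disjoint such gaps. An increment $\omega_{j+1}-\omega_j$ covering $g\ge0$ of them is at least $\max\{\alpha,gb\}\ge\alpha+g(b-\alpha)$. Therefore
\[
\liminf_{k\to\infty}\frac{\omega_k}k\ge\alpha\Big(1+\frac{b-\alpha}T\Big)>\alpha,
\]
again contrary to Proposition \ref{p:growth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
For (i), take $F(x,\nu)=|\nu|$. In a small ball each hypersurface of Theorem \ref{t:main} is two-sided, stationary, and stable outside an $\Ha^{n-2}$-negligible closed set. By \cite[Theorem 3]{SS}, its closure is then smooth outside a set of dimension at most $n-7$.

For (ii), we use the removable singularity theorem of \cite{DHW}. It states that, under the ellipticity bound in (ii), a stationary surface which is smooth and stable away from a point extends smoothly across that point.
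\end{proof}

\section{Proof of Theorems \ref{t:width} and \ref{t:core}}

In this section $N$ is either $M$, with no assumption on $\cM$, or a core, with $\cM$ finite. We fix $k\ge1$ and write $\omega=\omega_k(N)$ and $\Lambda=\omega+1$.

\subsection{Pull-tight}
A sequence of $k$-sweepouts is \emph{minimizing} if $I(\Phi_j)\to0$ and $\EE(\Phi_j)\to\omega$. Its \emph{critical set} $\mathbf C$ consists of the limits of $\mu(u^j_{x_j})$, along subsequences, where $\EE(u^j_{x_j},\ell^j_{x_j})\to\omega$. It is a nonempty subset of the compact space of measures on $N$ with mass at most $\omega$.

\begin{Definition}
A measure in this space is \emph{removable} if it has a neighborhood $O$ with the following property: for every minimizing sequence, with critical set $\mathbf C$, there is another one with critical set contained in $\mathbf C\setminus O$. The other measures are \emph{essential}, and form a compact set $\cE$.
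\end{Definition}

Finitely many removals can be performed one after another. By compactness,
\begin{equation}\label{e:ess}
\text{every neighborhood of $\cE$ contains the critical set of a minimizing sequence.}
\end{equation}
In particular $\cE\ne\emptyset$. If $N=M$, then mass is continuous, so every essential measure has mass $\omega$.

To prove that $\mu_0$ is removable, it suffices to find an open set $O\ni\mu_0$ and $c>0$ with the following property. Every minimizing sequence can be changed into sweepouts $(X,\tilde u,\ell)$, with impurity tending to zero, such that for each $x$ there is $y$ with
\begin{equation}\label{e:tight}
\EE(\tilde u_x,\ell_x)+c\|\mu(\tilde u_x)-\mu(u_y)\|_*^2+c\ind_O(\mu(u_y))\le\EE(u_y,\ell_y)+o(1),
\end{equation}
where $o(1)$ is uniform in $x$.

\begin{Lemma}\label{l:atom}
Essential measures have no atoms.
\end{Lemma}

\begin{proof}
Let $\mu_0(\{p\})>0$. In a chart centered at $p$, let $Y=-\psi(|x|/r)x$, where $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. Let $\varphi_t$ be its flow. The integrand in \eqref{e:first} is at most $-(n-Cr)F$ on $\B_r$, and at most $CF$ on $\B_{2r}\setminus\B_r$. Fix $r$ such that $\mu_0(\B_{3r}\setminus\{0\})$ is much smaller than $\mu_0(\{0\})$. Then there are $c,t_0>0$ and a neighborhood $O'$ of $\mu_0$ such that
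\[
\EE(u\circ\varphi_{-t},\ell)\le\EE(u,\ell)-ct,\qquad\|\mu(u\circ\varphi_{-t})-\mu(u)\|_*\le Ct,
\]
whenever $\EE(u,\ell)\le\Lambda$, $\mu(u)\in O'$ and $0\le t\le t_0$.

Let $t(\mu)\in[0,t_0]$ be continuous, zero outside $O'$, and equal to $t_0$ on an open set $O\ni\mu_0$. Write $t(x)=t(\mu(u_x))$. Subdivide $X$ so that $u_x$ and $t(x)$ oscillate by $o(1)$ on each simplex. Put $\tilde u_v=u_v\circ\varphi_{-t(v)}$ at the vertices and extend affinely. The impurity still tends to zero.

If $x=\sum t_vv$, convexity and (so3) give $e(\tilde u_x,\ell_x)\le\sum t_ve(\tilde u_v,\ell_v)$. Let $\beta$ be the mass of the difference. Let $y$ be the vertex with $t_y>0$ for which $\EE(u_y,\ell_y)$ is largest. Then
\begin{gather*}
\EE(\tilde u_x,\ell_x)+\beta+ct(y)\le\EE(u_y,\ell_y)+o(1),\\
\|\mu(\tilde u_x)-\mu(u_y)\|_*\le\beta+Ct(y)+o(1).
\end{gather*}
These imply \eqref{e:tight}.
\end{proof}

\subsection{Almost minimality}
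A state of energy at most $2\Lambda$ is \emph{$\kappa$-minimal in $U$} if it is a local minimizer in $U$ of $G$, with parameter $\kappa$, for some $\mu'$ of mass at most $\Lambda$.

\begin{Definition}
A measure $\mu$ is \emph{almost minimizing} in an open set $U\subset\subset\hat N$ if there are $\kappa_j$-minimal states $(u_j,\ell_j)$ in $U$ with $\kappa_j\to0$, $I(u_j)\to0$ and $\mu(u_j)\to\mu$ in $N$.
\end{Definition}

\begin{Proposition}\label{p:am}
Let $U_0,\dots,U_k\subset\subset\hat N$ be open sets with disjoint closures. Every essential measure is almost minimizing in one of them.
\end{Proposition}

The proof uses two lemmas. The first leads any nearly pure state to a $\kappa$-minimal one.

\begin{Lemma}\label{l:path}
Let $U\subset\subset\hat N$ be open, and let $\psi\in C_c^\infty(\hat N;[0,1])$ equal $1$ near $\overline U$. Let $0\le\kappa\le1/(12\Lambda)$ and $0<\delta\le1$. There is $\eta\in(0,\delta/4)$ such that every state with $\EE(u,\ell)\le\Lambda$ and $I(u)\le\eta$ admits a piecewise affine path $(u^t)_{t\in[0,1]}$ with the following properties: $u^0=u$, $u^t=u$ outside $\spt\psi$, $I(u^t)\le\delta$,
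\begin{equation}\label{e:path}
\EE(u^t,\ell)+\kappa\|\mu(u^t)-\mu(u)\|_*^2\le\EE(u,\ell)+\delta,
\end{equation}
and $(u^1,\ell)$ is $\kappa$-minimal in $U$.
\end{Lemma}

\begin{proof}
Define $G$ using $\mu'=\mu(u)$, so that \eqref{e:path} reads $G(u^t)\le G(u)+\delta$.

\emph{Step 1: purification.} We claim that, if $\eta$ is small, there is $v_0$ with $|v_0|=1$ in $U$, $v_0=u$ outside $\spt\psi$, $\|v_0-u\|_{L^1}\le\delta/4$ and $G(v_0)\le G(u)+\delta$.

Suppose that this fails for states $(u_i,\ell_i)$ with $I(u_i)\to0$. Passing to a subsequence, $\ell_i=\ell$, $u_i\to\chi$ in $L^1$ with $|\chi|=1$, and $e_i:=e(u_i,\ell)\to e_\infty\ge e(\chi,\ell)$ vaguely in $\hat N$. Put $v_0=u_i+\psi(\chi-u_i)$. Up to a measure of mass $o(1)$,
\[
e(v_0,\ell)\le\tilde e_i:=(1-\psi)e_i+\psi\,e(\chi,\ell).
\]
Moreover $e_i-\tilde e_i\to\sigma:=\psi(e_\infty-e(\chi,\ell))\ge0$. By monotonicity of $G$,
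\[
\limsup_i\big(G(v_0)-G(u_i)\big)\le-\sigma(\hat N)+\kappa\|\sigma\|_*^2\le0,
\]
a contradiction.

\emph{Step 2: descent.} Consider the $L^1$-compact set of all $v$ with $|v|=1$ in $U$, $v=v_0$ outside $U$, and $G(v)\le G(v_0)$. Let $v_{m+1}$ minimize $G$ among its elements within $L^1$ distance $\delta/2$ of $v_m$. Stop when $v_m$ is itself such a minimizer.

The process does stop. Otherwise $G(v_m)$ would decrease strictly, while compactness gives $m'>m+1$ with $\|v_{m'}-v_m\|_{L^1}\le\delta/2$, and so $G(v_{m+1})\le G(v_{m'})$.

Join $u,v_0,v_1,\dots$ by segments. Convexity of $G$ gives \eqref{e:path}. The bound on the impurity holds because $I$ is $1$-Lipschitz in $L^1$ and $I(v_m)=I(v_0)$.
\end{proof}

Now let $U_a\subset\subset U_a'\subset\subset\hat N$, $a=0,\dots,k$, with the $U_a'$ disjoint. Fix cutoffs $\psi_a\in C_c^\infty(U_a')$ as in Lemma \ref{l:path}, and let $\eta$ work for all of them. Let $(X,u,\ell)$ be a $k$-sweepout with energy at most $\Lambda$ and impurity at most $\eta$.

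Subdivide $X$ so that $\|u_x-u_y\|\le\delta$ on each simplex, and then pass to the barycentric subdivision. Let $a(v)$ be the dimension of the simplex of which the vertex $v$ is the barycenter, and let $t_v(x)$ be the barycentric coordinates. By \emph{the vertices of $x$} we mean those with $t_v(x)>0$. They have different $a(v)$, and their labels are totally ordered.

Declare an invariant set of vertices \emph{active}. For each active $v$, let $u_v^t$ be the path of Lemma \ref{l:path} for $(u_v,\ell_v)$ and $U_{a(v)}$, chosen so that $u_{-v}^t=-u_v^t$. An active vertex is \emph{complete at $x$} if $t_v(x)\ge\frac1{2(k+1)}$.

\begin{Lemma}\label{l:def}
There is a $k$-sweepout $(X,\tilde u,\ell)$, with impurity at most $C\delta$, such that for every $x$:
\begin{itemize}
\item[(i)] $\tilde u_x=u_v^1$ in $U_{a(v)}$ if $v$ is complete at $x$;
\item[(ii)] $\tilde u_x=u_x$ outside $\bigcup_a U_a'$, and $\mu(\tilde u_x)(U_a')\le\mu(u_x)(U_a')+C\delta$ if $U_a'\subset N$;
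\item[(iii)] if $y$ is a vertex of $x$ with the largest label, then
\begin{multline*}
\EE(\tilde u_x,\ell_x)+\frac\kappa{4(k+1)}\|\mu(\tilde u_x)-\mu(u_y)\|_*^2\\
+\frac\kappa2\sum_{v\text{ complete at }x}\|\mu(u_v^1)-\mu(u_v)\|_*^2\le\EE(u_y,\ell_y)+C\delta .
\end{multline*}
\end{itemize}
The constant $C$ is independent of $\delta$ and of the sweepout.
\end{Lemma}

\begin{proof}
Let $\psi_a'\in C_c^\infty(U_a';[0,1])$ equal $1$ on $\spt\psi_a$. Put $\tau_v=\min\{4(k+1)t_v(x),2\}$ and $t(v)=(\tau_v-1)_+$, and define
\[
\tilde u_x=u_x+\sum_{v\text{ active}}\Big(\min\{\tau_v,1\}\,\psi'_{a(v)}(u_v-u_x)+u_v^{t(v)}-u_v\Big).
\]
The nonzero summands have disjoint supports. At each point $\tilde u_x$ is either a convex combination of $u_x$ and some $u_v$, or a value of $u_v^{t(v)}$. Hence $|\tilde u_x|\le1$, and (so2) and (i) hold.

Let $v$ be an active vertex of $x$, and write $W=U'_{a(v)}$ and $\Delta_v=\|\mu(u_v^{t(v)})-\mu(u_v)\|_*$. In $W$, the functions $\tilde u_x$ and $u_v^{t(v)}$ differ by at most $C\delta$ in norm, which gives the bound on the impurity. Using $\ell_x\le\ell_v\le\ell_y$ and \eqref{e:path}, we get
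\begin{align*}
e(\tilde u_x,\ell_x)(W)&\le e(u_v^{t(v)},\ell_v)(W)+C\delta\le e(u_v,\ell_v)(W)-\kappa\Delta_v^2+C\delta\\
&\le e(u_y,\ell_y)(W)-\kappa\Delta_v^2+C\delta .
\end{align*}
This proves (ii). Outside these sets $\tilde u_x=u_x$, so summation gives
\[
\EE(\tilde u_x,\ell_x)+\kappa\sum_v\Delta_v^2\le\EE(u_y,\ell_y)+C\delta.
\]
Since $\|\mu(\tilde u_x)-\mu(u_y)\|_*\le\sum_v\Delta_v+C\delta$, (iii) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:am}]
Suppose that $\mu_0$ is almost minimizing in none of the $U_a$. Then, for some small $\gamma>0$, no $\gamma$-minimal state in any $U_a$ has both $I(u)\le\gamma$ and $\|\mu(u)-\mu_0\|_*\le2\gamma$.

Apply Lemma \ref{l:def} along a minimizing sequence, with $\kappa=\gamma$ and with $\delta\to0$ slowly. Let the active vertices be those with $\|\mu(u_v)-\mu_0\|_*\le\gamma$. For each of them $\|\mu(u_v^1)-\mu(u_v)\|_*\ge\gamma$.

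If $\|\mu(u_y)-\mu_0\|_*<\gamma/2$, then all the vertices of $x$ are active, and one of them is complete. So (iii) gives \eqref{e:tight}, and $\mu_0$ is removable.
\end{proof}

\subsection{Regularity}
\begin{Proposition}\label{p:struct}
Every essential measure has the form $\mu=\sum_im_iF(x,\nu)\,\Ha^n|_{\Gamma_i}$. Here the $m_i$ are positive integers, and the $\Gamma_i$ are the components of a system $S\subset N$. Each $\Gamma_i$ belongs to $\cM$ and satisfies $\overline{\Gamma_i}\subset N$.
\end{Proposition}

\begin{proof}
By Proposition \ref{p:am}, $\mu$ is almost minimizing near every point of $\hat N$ outside a set $Z_0$ of at most $k$ points.

Let $\mu$ be almost minimizing in $U\subset N$. By Theorem \ref{t:reg}, the corresponding hypersurfaces $T_j$ satisfy the assumptions of Theorem \ref{t:comp}, with $F_j=(1+w_j)F$. So in $U$, $\mu$ is the energy measure of a stable $F$-minimal hypersurface with integer multiplicity, $\Ha^{n-2}$-negligible singular set, and $A\in L^2_{\rm loc}$.

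Near a point of $\partial\hat N\setminus Z_0$, apply Theorem \ref{t:comp} in a chart extending across the face. The limit lies on one side of the face. By the classical maximum principle, it coincides with the face near each regular point of contact. Thus the closure of its part in $N$ meets the face in an $\Ha^{n-2}$-negligible set.

Let $S$ be the set of points of $N$ near which $\mu$ is a positive integer multiple of the energy measure of an $F$-minimal hypersurface. By the above, $S$ is a system. By Lemma \ref{l:atom}, $\mu$ is concentrated on $S$. The multiplicity is constant on each component $\Gamma$.

Each face of $N$ remains contracting after cutting along $\Gamma$. So Proposition \ref{p:sep}(i) and \eqref{e:dist} give $\overline\Gamma\subset N$. By Lemma \ref{l:stat}(ii), $\Gamma$ is stationary.

A closed $\Ha^{n-2}$-negligible subset of $\Gamma$ has zero capacity in $\Gamma$. Hence $\Gamma$ is stable in every $U\subset N$ where $\mu$ is almost minimizing. If $\Gamma$ were unstable in every punctured ball around some point, it would be unstable in $k+1$ concentric annuli with disjoint closures. This contradicts Proposition \ref{p:am}. So $\Gamma\in\cM$.
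\end{proof}

\begin{proof}[Proof of Theorem \ref{t:width}]
Every $k$-sweepout of $M$ contains a function with $\int_Mu_x=0$, so $\omega_k(M)>0$ by the Poincar\'e inequality. Apply Proposition \ref{p:struct} to an essential measure, which has mass $\omega_k(M)$. If $n=2$, then $\Sing S\subset Z_0$.
\end{proof}

From now on $\cM$ is finite and $N$ is a core.

\begin{Lemma}\label{l:one}
The set $\cE$ is finite. Each of its nonzero elements has compact support in $N$, and its mass is an integer multiple of $a(\Gamma)$ for some $\Gamma\in\cM$ inside $N$.
\end{Lemma}

\begin{proof}
By Propositions \ref{p:struct} and \ref{p:core}, a nonzero essential measure $\mu$ is carried by a single $\Gamma$, with some multiplicity $m$. It remains to show that $m$ is even if $\Gamma$ is one-sided. In that case $N\setminus\overline\Gamma$ is connected.

Take a ball centered on $\Gamma$ in which $\mu$ is almost minimizing, and the corresponding $u_j$. A subsequence converges to some $\chi$ with $|\chi|=1$ and $\mu(\chi)\le\mu$. So $\chi$ is constant. Near a point of smooth convergence, $u_j$ changes sign across exactly $m$ sheets. Hence $m$ is even.
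\end{proof}

\subsection{No loss of energy at the boundary}
An essential measure could have mass less than $\omega$, with the remaining energy sitting at the boundary. We now use the labels to dispose of such measures.

\begin{Proposition}\label{p:noloss}
Some essential measure has mass $\omega$.
\end{Proposition}

We need a substitute for the mean convex foliation near a contracting face.

\begin{Lemma}\label{l:collar}
For each face $\Sigma$ of $N$ there are $\rho>0$ and a set $K^*\supset\{d_\Sigma<\rho\}$ with the following property. For every $\delta>0$ there is a finite chain $K^*=K^0\supset K^1\supset\dots\supset K^m=\emptyset$ such that $|K^j\setminus K^{j+1}|\le\delta$ and
\begin{equation}\label{e:collar}
P_\Sigma(K\cap K^j)\le P_\Sigma(K)\qquad\text{for all }K\subset K^*.
\end{equation}
\end{Lemma}

\begin{proof}
Write $P=P_\Sigma$. Choose $\eta<|N|$ such that $P(K)\ge P(\emptyset)$ for $|K|\le2\eta$. Let $K^*_\rho$ minimize $P$ among the sets $K\supset\{d_\Sigma<\rho\}$ with $|K|\le\eta$.

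Cover the singular set of the system defining $N$ by finitely many balls with $\sum r_l^n$ small. Compare $K^*_\rho$ with the union of $\{d_\Sigma<\rho\}$ and these balls, intersected with $N$. Outside the balls, $\{d_\Sigma=\rho\}$ is a smooth parallel hypersurface for small $\rho$. Hence $\limsup_{\rho\to0}P(K_\rho^*)\le P(\emptyset)$. Every limit of $K_\rho^*$ is therefore a local minimizer, and is empty by Lemma \ref{l:trivial}. Fix $\rho$ so that $K^*:=K_\rho^*$ has volume less than $\eta$.

Let $K^{j+1}$ minimize $P$ among the sets $K\subset K^j$ with $|K^j\setminus K|\le\delta$. Stop when $K^j$ is itself a minimizer. As in Lemma \ref{l:path}, this happens at some step $m$. We claim that
\begin{equation}\label{e:out}
P(K^j)\le P(K)\qquad\text{if }K\supset K^j\text{ and }|K\cup K^*|\le\eta .
\end{equation}
For $j=0$ this holds by construction. If it holds for $j$, then submodularity gives
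\begin{equation}\label{e:out2}
P(K\cap K^j)\le P(K)\qquad\text{whenever }|K\cup K^*|\le\eta.
\end{equation}
If also $K\supset K^{j+1}$, the left side is at least $P(K^{j+1})$. This proves \eqref{e:out} and \eqref{e:out2} for all $j$, and in particular \eqref{e:collar}.

Finally, for $K$ close to $K^m$ we have $P(K)\ge P(K\cap K^m)\ge P(K^m)$. So $K^m$ is a local minimizer, and $K^m=\emptyset$ by Lemma \ref{l:trivial}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:noloss}]
We may assume $N\ne M$. Suppose that all essential measures have mass at most $\omega-2\beta$, with $\beta>0$. We construct sweepouts with arbitrarily small impurity and energy below $\omega$ by a fixed amount.

\emph{Step 1: choice of the constants.} Write $d_i=d_{\Sigma_i}$. By Proposition \ref{p:sep} and Lemmas \ref{l:one} and \ref{l:collar}, there is $\rho>0$ such that:
\begin{itemize}
\item the faces are at mutual distance greater than $2\rho$;
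\item $C_i:=\{d_i<\rho\}\subset K_i^*$;
\item no essential measure charges $C_i$.
\end{itemize}
Choose $0<r_0<\dots<r_k<\rho$ such that the sets $\{d_i<r_a\}$ have finite perimeter. Choose $\varrho>0$ so small that the intervals $[r_a-3\varrho,r_a+3\varrho]$ are disjoint and contained in $(\varrho,\rho)$. Put
\[
U_a=\bigcup_i\{|d_i-r_a|<2\varrho\},\qquad U_a'=\bigcup_i\{|d_i-r_a|<3\varrho\}.
\]
By \eqref{e:dist}, these lie in the compact set $D=\{x\in N:\dist(x,\partial N)\ge\varrho\}$.

Since $C_i\cap N$ is connected, there is a smooth connected open set $O_i\subset\subset C_i\cap N$ containing all the sets $C_i\cap\overline{U_a'}$. If $\mu(u)(O_i)$ and $I(u)$ are small, then by the Poincar\'e inequality $u$ is close in $L^1(O_i)$ to a constant $\sigma_i(u)\in\{\pm1\}$.

Let $\eps_0$ be small, depending on these choices. Take $\gamma>0$ such that every measure within $2\gamma$ of $\cE$ satisfies $\mu(\bigcup_iO_i)<\eps_0$ and $\mu(D)<\omega-\beta$. By \eqref{e:ess}, there are a minimizing sequence and $\eps>0$ such that, in all sufficiently late sweepouts,
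\begin{equation}\label{e:deficit}
\dist(\mu(u_x),\cE)\ge\gamma/4\quad\Longrightarrow\quad\EE(u_x,\ell_x)\le\omega-\eps .
\end{equation}
Fix a small $\delta>0$, and take a sweepout sufficiently far along this sequence.

\emph{Step 2: clearing a layer.} Apply Lemma \ref{l:def} with $\kappa=0$. The active vertices are those with $\dist(\mu(u_v),\cE)\le\gamma$.

Let $v$ be active and $a=a(v)$. By \eqref{e:path}, $\mu(u_v^1)(\bigcup_iO_i)\le\eps_0+\delta$. By Theorem \ref{t:reg} and the density bound of Lemma \ref{l:sob}, $u_v^1$ is then locally constant on $\{|d_i-r_a|<\varrho\}$. It is also close in $L^1(O_i)$ to a constant, which is $\sigma_i(u_v)$ because $u_v^1=u_v$ on $O_i\setminus U_a'$. Hence $u_v^1=\sigma_i(u_v)$ on $\{|d_i-r_a|<\varrho/2\}$.

The signs $\sigma_i=\sigma_i(u_x)$ are constant on each simplex having an active vertex. So
\begin{equation}\label{e:clear}
\tilde u_x=\sigma_i\quad\text{near }\{d_i=r_{a(v)}\}\qquad\text{if $v$ is complete at $x$.}
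\end{equation}

\emph{Step 3: sweeping the collars.} Take the chains $K_i^j$ of Lemma \ref{l:collar}. Let $\zeta_{i,a}^\theta$, $\theta\in[0,1]$, be the piecewise affine path through the indicator functions of the sets $\{d_i<r_a\}\setminus K_i^j$. It goes from $0$ to $\ind_{\{d_i<r_a\}}$.

Suppose that $u=\sigma_i$ near $\{d_i=r_a\}$. We claim that, for any label, replacing $u$ by $u+\zeta_{i,a}^\theta(\sigma_i-u)$ does not increase the energy. Let $z=\frac12(1-\sigma_iu)\ind_{\{d_i<r_a\}}$. By the coarea formula, the energy in $\{d_i<r_a\}$ equals
\[
j_i\FF(\Sigma_i)+\int_0^1P_{\Sigma_i}(\{z>t\})\,dt\qquad\text{if }s_i=-\sigma_i.
\]
If $s_i=\sigma_i$, one has to add $\int_{\Sigma_i}(2z-1)F$. By \eqref{e:collar}, neither term increases when $z$ is multiplied by $\ind_{K_i^j}$. Convexity gives the claim for all $\theta$.

Put $\theta_v(x)=\min\{1,(2(k+1)t_v(x)-1)_+\}$. Let $u_x'=\tilde u_x$ outside $\bigcup_iC_i$, and also when $x$ has no active vertex. Otherwise define $u'_x$ by
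\[
\sigma_i-u'_x=(\sigma_i-\tilde u_x)\prod_{v\text{ active}}\big(1-\zeta_{i,a(v)}^{\theta_v(x)}\big)\qquad\text{in }C_i .
\]
This family is odd and continuous, because $BV\cap L^\infty$ is a Banach algebra. Each factor is within $\delta$ of an indicator function in $L^1$, so the impurity is at most $C\delta$.

Only complete vertices contribute nontrivial factors, and each factor preserves \eqref{e:clear}. By the claim and Lemma \ref{l:def}(iii),
\begin{equation}\label{e:sweep}
\EE(u'_x,\ell_x)\le\EE(\tilde u_x,\ell_x)\le\EE(u_y,\ell_y)+C\delta
\end{equation}
for some vertex $y$ of $x$.

\emph{Step 4: relabeling.} Let $Y$ be the union of the closed simplices that meet the set $\{x:\dist(\mu(u_x),\cE)\le\gamma/2\}$. All its vertices are active. Each $x\in Y$ has a vertex with $\theta_v(x)=1$, so $u_x'=\sigma_i$ near each face $\Sigma_i$.

Apply the factors of that vertex first, and then the others. The claim of Step 3 and Lemma \ref{l:def}(ii) give, for the label $\ell^0_i:=(0,\sigma_i)$,
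\begin{equation}\label{e:inY}
\EE(u'_x,\ell^0)\le\mu(\tilde u_x)(D)\le\mu(u_x)(D)+C\delta\le\omega-\beta+C\delta .
\end{equation}

For a label $\ell$ at a point of $Y$, set $\ell_i^\sharp=(j_i,\sigma_i)$ if $s_i=\sigma_i$, and $\ell_i^\sharp=(j_i+1,\sigma_i)$ otherwise. The map $\ell\mapsto\ell^\sharp$ preserves the order, and $\ell^\sharp$ dominates both $\ell$ and $\ell^0$. Since $u_x'=\sigma_i$ on $\Sigma_i$, we also have $\EE(u'_x,\ell^\sharp)=\EE(u'_x,\ell)$. Define
\[
\ell'_x=\begin{cases}\ell^0&\text{in the interior of $Y$ in $X$},\\ \ell_x^\sharp&\text{on the frontier of }Y,\\ \ell_x&\text{outside }Y.\end{cases}
\]
These properties show that $\ell'$ satisfies (so3). So $(X,u',\ell')$ is a $k$-sweepout.

In the interior of $Y$ its energy is bounded by \eqref{e:inY}. Elsewhere $\dist(\mu(u_x),\cE)>\gamma/2$, so \eqref{e:sweep} and \eqref{e:deficit} bound it by $\omega-\eps+C\delta$. Letting $\delta\to0$ contradicts the definition of $\omega$.
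\end{proof}

\begin{proof}[Proof of Theorem \ref{t:core}]
The first claim follows from Lemma \ref{l:one} and Proposition \ref{p:noloss}.

Let $N=M$, and choose a ball $B$ whose closure avoids the closures of all elements of $\cM$. Apply \eqref{e:ess} with $k+1$ in place of $k$. By the Poincar\'e inequality, we obtain a minimizing sequence and $\eps>0$ such that, eventually, all states of energy at least $\omega_{k+1}-\eps$ satisfy $|\int_Bu_x|>|B|/2$.

In a fine subdivision, let $Y$ be the union of the closed simplices that meet $\{x:\int_Bu_x=0\}$. On $Y$ the energy is below $\omega_{k+1}-\eps$. Off $Y$ the sign of $\int_Bu_x$ is odd and continuous. By (LS), $\omega_k\le\omega_{k+1}-\eps$.
\end{proof}

\section{Technical Propositions}\label{s:tech}

This section proves Theorem \ref{t:comp}, Lemma \ref{l:stat} and Proposition \ref{p:sep}. It uses nothing from the two preceding sections.

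\subsection{Compactness without density bounds}
For a unit vector $\xi\in\R^{n+1}$, the \emph{tilt} of a hypersurface is $g_\xi:=(1-(\nu\cdot\xi)^2)^{1/2}$. It is the sine of the angle between the lines $\R\nu$ and $\R\xi$, which is a distance on projective space.

\begin{Lemma}\label{l:dg}
There are $\theta,\tau_0>0$, depending only on $n$ and on bounds for the ellipticity and the derivatives of $F$ in $\B_1$, such that the following holds. Let $\Sigma\subset\B_1$ be two-sided and $F$-minimal, with finite area and $\cQ(\phi)\ge-\int\phi^2$. Assume that $\B_1\cap\Sing\Sigma$ is $\Ha^{n-2}$-negligible and has zero capacity. If
\[
\Ha^n(\Sigma\cap\{g_\xi>\theta\})\le\tau_0,
\]
then $\overline\Sigma\cap\B_{1/16}$ is the intersection of $\B_{1/16}$ with finitely many disjoint $F$-minimal graphs over the disk $\xi^\perp\cap\B_{1/4}$. These graphs satisfy uniform interior estimates.
\end{Lemma}

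\begin{proof}
\emph{Step 1: the tilt inequality.} Write $g=g_\xi$, $v=\nu\cdot\xi$ and $p=\tr(A\Psi A)$. Differentiating $H_F=\tr(\Psi A)+O(1)$ under translations gives $|\cJ v|\le C(1+|A|)$. By \eqref{e:jac}, $Lv=-pv+O(1+|A|)$.

Where $g>0$, choose an orthonormal tangent frame with $\epsilon_1=\xi^\top/g$. Then $\nabla v=gA\epsilon_1$, and
\[
Lg+pg=-\frac vgLv-\frac{\langle\Psi\nabla v,\nabla v\rangle}{g^3}+pg=\frac1g\Big(\sum_{i\ge2}\langle\Psi A\epsilon_i,A\epsilon_i\rangle+O(1+|A|)\Big).
\]
Since $\tr(\Psi A)=O(1)$, the entry $A_{11}$ is controlled by the others, so $|A|^2\le C\sum_{i\ge2}|A\epsilon_i|^2+C$. Consequently, if $\theta\le1/20$ is small and $0<b\le2\theta$,
\[
Lg+q(g-b)\ge\frac{c|A|^2-C}g\qquad\text{on }\{g>b\}.
\]
Insert $\phi=(g-b)_+\psi$ in the bound for $\cQ$ and integrate by parts. This gives
\begin{equation}\label{e:tilt}
\int_\Sigma\frac{(g-b)_+}g|A|^2\psi^2\le C\int_{\{g>b\}}\big(|\nabla\psi|^2+\psi^2\big).
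\end{equation}
By zero capacity, \eqref{e:tilt} and the Michael--Simon inequality hold with cutoffs $\psi\in C_c^1(\B_1)$.

\emph{Step 2: iteration.} Let $b_j=(2-2^{-j})\theta$, $r_j=\frac12+2^{-j-1}$, $S_j=\Sigma\cap\B_{r_j}\cap\{g>b_j\}$ and $Y_j=\Ha^n(S_j)$. By \eqref{e:tilt}, $\int_{S_{j+1}}|A|^2\le C^{j+1}Y_j$.

Take the product of a radial cutoff and a cutoff in $g$, equal to $1$ on $S_{j+2}$ and vanishing outside $S_{j+1}$. Since $|\nabla g|\le|A|$, the Michael--Simon inequality gives
\[
Y_{j+2}^{(n-1)/n}\le C^{j+1}\theta^{-1}\int_{S_{j+1}}(1+|A|)\le C^{j+1}\theta^{-1}Y_j .
\]
If $\tau_0$ is small, then $Y_j\to0$. So $g\le2\theta$ on $\Sigma\cap\B_{1/2}$.

\emph{Step 3: graphs.} Let $\pi$ be the projection onto $\xi^\perp$, let $D=\xi^\perp\cap\B_{1/4}$, and let $Z=\pi(\overline{\B_{2/5}}\cap\Sing\Sigma)$. Take $x_0\in\Sigma\cap\B_{1/16}$ with $y_0=\pi(x_0)\notin Z$. Such points are dense in $\Sigma\cap\B_{1/16}$.

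Since $\Ha^{n-2}(Z)=0$, for almost every pair $y,y'\in D$ the solid triangle $y_0yy'$ misses $Z$. By the bound on $g$, this triangle lifts to $\Sigma\cap\B_{2/5}$, starting from $x_0$. So radial lifting defines a Lipschitz function on $D$. Its graph contains $x_0$, lies in $\overline\Sigma$, and lies in $\Sigma$ over $D\setminus Z$.

This function solves the Euler--Lagrange equation off $Z$. It is Lipschitz and $\Ha^{n-1}(Z)=0$, so it is a weak solution in $D$. Hence it is smooth, with uniform interior estimates.

As $\Sigma$ is embedded and $D\setminus Z$ is connected, two such graphs are ordered. By the maximum principle they are equal or disjoint. There are finitely many, since the area is finite.
\end{proof}

The next lemma supplies the hypothesis of Lemma \ref{l:dg}. It uses embeddedness, but neither an equation nor an area bound.

\begin{Lemma}\label{l:par}
For each $\theta\in(0,1)$ there is $\delta>0$ such that, for each $\tau>0$, there is $\eps>0$ with the following property. Let $\Sigma\subset\B_1$ be a hypersurface with $\Ha^{n-1}(\B_1\cap\Sing\Sigma)=0$. Let $\sigma=m\,\Ha^n|_\Sigma$ be a finite measure, with $m\ge1$ locally constant. If $\int|A|^2\,d\sigma\le\eps$, then $\sigma(\B_\delta\cap\{g_\xi\ge\theta\})\le\tau$ for some $\xi$.
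\end{Lemma}

\begin{proof}
Let $\beta=\theta/100$, and let $\delta$ be a small multiple of $\theta$. Suppose that the conclusion fails. Cover projective space by finitely many open balls of radius $\beta$. We find $c=c(n,\theta,\tau)>0$ and directions $\xi_1,\xi_2$, at distance at least $\theta-\beta$, such that $S_i=\Sigma\cap\B_\delta\cap\{g_{\xi_i}<\beta\}$ has $\sigma(S_i)\ge c$ for $i=1,2$.

Let $\pi$ be the projection onto $\xi_1^\perp$, and let $v\in\xi_1^\perp$ be a unit vector. Lift $v$ by $\pi$ to a tangent field on $\{g_{\xi_1}<3\beta\}$. The lift has length at most $2$, and its flow preserves $|\nu\cdot\xi_1|\sigma$. Almost every trajectory avoids $\Sing\Sigma$, because this set has negligible projection on $\{\xi_1,v\}^\perp$.

For $x\in S_1$, let $T(x,v)$ be the first time at which $g_{\xi_1}=2\beta$, truncated at $4\delta$. If $T<4\delta$, then $\int_0^T|A|^2\,dt\ge\beta^2/(16\delta)$. On the other hand, the invariance of the measure gives
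\[
\int_{S_1}\int_0^{T(x,v)}|A|^2\,dt\,d\sigma(x)\le C\delta\eps .
\]
Averaging in $v$, we find $x_1\in S_1$ such that $T(x_1,v)=4\delta$ outside a set of directions of measure $O(\eps)$. Here and below $O(\eps)$ depends on $n,\theta,\tau$. Hence $\pi(\Sigma\cap\B_{10\delta}\cap\{g_{\xi_1}<2\beta\})$ covers $\xi_1^\perp\cap\B_{3\delta}$ up to a set of measure $O(\eps)$. The same holds for $\xi_2$.

Now slice by the planes $\Pi_y=y+\mathrm{span}(\xi_1,\xi_2)$, where $y\in\{\xi_1,\xi_2\}^\perp$ and $|y|<\delta$. If $\eps$ is small, the theorems of Fubini and Sard and the coarea formula give $y$ such that:
\begin{itemize}
\item $\Pi_y$ misses $\B_1\cap\Sing\Sigma$ and is transversal to $\Sigma$;
\item $\int_{\Sigma\cap\Pi_y}|A|^2\le\beta^2$;
\item for $i=1,2$, $\Sigma\cap\Pi_y\cap\B_{10\delta}$ contains a point where $g_{\xi_i}<2\beta$.
\end{itemize}
Follow the curve $\Sigma\cap\Pi_y$ from the $i$-th point, for length $1/2$ in both directions. Along this arc $g_{\xi_i}<3\beta$, so its unit tangent has scalar product less than $3\beta$ with $\xi_i$. As $\delta\ll\theta$, the two arcs cross. At the crossing, the normal line of $\Sigma$ is within $3\beta$ of both $\xi_1$ and $\xi_2$, which is impossible.
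\end{proof}

\begin{proof}[Proof of Theorem \ref{t:comp}]
By \eqref{e:stab} and zero capacity, $\int|A_j|^2$ is locally bounded, and so is the isotropic first variation of $\Sigma_j$. By Allard's compactness theorem \cite[\S42]{Si}, a subsequence converges to an integral varifold $V$. We may assume that $|A_j|^2\Ha^n|_{\Sigma_j}$ converges to a Radon measure $\mathfrak m$.

Work in a chart, on small balls rescaled to unit size. Take $\theta,\tau_0$ from Lemma \ref{l:dg}. Take $\delta,\eps$ from Lemma \ref{l:par}, with $\tau=\frac12\tau_0(\delta/2)^n$.

Let $Z$ be the closed set of points near which the $\overline{\Sigma_j}$ are not eventually unions of disjoint graphs with uniform estimates. Off $Z$ the convergence is smooth. By the maximum principle, the limit there is an embedded $F$-minimal hypersurface $\Sigma$ with locally constant multiplicity. It is stable, and $|A|^2\|V\|\le\mathfrak m$ on $\Sigma$.

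If $\mathfrak m(\overline{B_r(x)})<\eps r^{n-2}$ for some small $r$, then Lemmas \ref{l:par} and \ref{l:dg} apply to $\Sigma_j$ for large $j$, and $x\notin Z$. Therefore $Z$ has locally finite $\Ha^{n-2}$ measure \cite[\S3]{Si}. In particular $\|V\|(Z)=0$.

The Radon measure $|A|^2\|V\|$ on $\Sigma$ does not charge $Z$. By \cite[\S3]{Si}, for $\Ha^{n-2}$-a.e.\ $x\in Z$,
\[
r^{2-n}\int_{\Sigma\cap B_r(x)}|A|^2\,d\|V\|\to0\qquad\text{as }r\to0.
\]
At such a point, Lemma \ref{l:par} applies to $V$ itself in a small ball $B_r(x)$. It gives $\xi$ such that $V$ assigns mass at most $\tau r^n$ to the compact set of planes over $\overline{B_{\delta r/2}(x)}$ with $g_\xi\ge\theta$. By varifold convergence, for large $j$ the hypersurfaces $\Sigma_j$ satisfy the hypothesis of Lemma \ref{l:dg} in $B_{\delta r/2}(x)$. So $x\notin Z$. We conclude that $\Ha^{n-2}(Z)=0$.
\end{proof}

\subsection{Stationarity across the singular set}
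\begin{proof}[Proof of Lemma \ref{l:stat}]
In case (i), cut off the test field on balls covering $\Sing\Gamma$ with $\sum r_l^{n-1}$ arbitrarily small.

In case (ii), first let $Y$ be supported in a chart away from the finite set. Since $H_F=0$, the integrand of \eqref{e:first} equals $\Div_\Gamma W$ for the tangent field $W=FY-(Y\cdot\nu)D_\nu F$. It satisfies $|W|+|\nabla W|\le C(1+|A|)$.

On the oriented double cover of $\Gamma$, we can thus write $\Div_\Gamma W\,d\Ha^n=\sum_Jd\alpha_J\wedge dx^J$. Here $|J|=n-1$, and each $\alpha_J$ has integrable gradient and vanishes outside $\spt Y$. Almost every level set of $x^J$ is transversal to $\Gamma$ and misses $\Sing\Gamma$. The integral of $d\alpha_J$ over such a slice is zero. By the coarea formula, the first variation vanishes.

It remains to cross a point of the finite set, which we place at the origin of a chart. It suffices to prove $\Ha^n(\Gamma\cap\B_r)=o(r)$. Let $\rho$ be the norm dual to $F(0,\cdot)$, and put
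\[
t(x,\nu)=\frac{(\nu\cdot x)\,\big(D\rho(x)\cdot D_\nu F(x,\nu)\big)}{\rho(x)F(x,\nu)} .
\]
For the frozen integrand $F(0,\cdot)$, both $|\nu\cdot x|\le\rho F$ and $|D\rho\cdot D_\nu F|\le1$. Equality in the first forces $x/\rho=\pm D_\nu F$, and then $t=1$. By compactness and continuity, $1-t\le\gamma$ near the origin for some $\gamma<2$.

Test with $Y=\psi(\rho)x$, where $\psi$ is nonincreasing and constant near $0$. This is allowed, since cutting $Y$ off in $\B_\eps$ produces an error $O(\Ha^n(\Gamma\cap\B_\eps))$. By \eqref{e:first},
\[
\int_\Gamma(n-C\rho)\psi F\le\int_\Gamma|\psi'|\rho(1-t)F\le\gamma\int_\Gamma|\psi'|\rho F .
\]
So $m(r)=\FF(\Gamma\cap\{\rho<r\})$ satisfies $(n-Cr)m\le\gamma rm'$ in the sense of distributions. Hence $m(r)\le Cr^{n/\gamma}=o(r)$.
\end{proof}

\subsection{A strong maximum principle}
\begin{proof}[Proof of Proposition \ref{p:sep}]
Let $S$ be the system defining $\Om$, and write $P=P_\Sigma$ and $d=d_\Sigma$. If (i) fails, there are curves in $\hat\Om$, joining $\Sigma$ to another face $\Sigma'$, that shrink to a point $p\in M$. We construct a family of hypersurfaces through $p$ which sweeps out too much volume near $p$.

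\emph{Step 1: a monotone family.} Let $h_1\in C^\infty(M)$ be nonnegative and positive exactly on $\Om$. Let $h_0\in C_c^\infty(\hat\Om)$ be nonnegative, not identically zero on $\Sigma$, and zero on the other faces. Put $h=h_0+h_1$. Fix $\eta>0$ such that $P(K)\ge P(\emptyset)$ for $|K|\le\eta$. For $t>0$, let $K_t$ minimize
\[
J_t(K)=P(K)+\int_K(h_1-th)\qquad\text{among the sets with }|K|\le\eta .
\]
The only minimizer of $J_0$ is $\emptyset$. So $K_t\to\emptyset$ as $t\to0$, and $|K_t|<\eta/3$ for $t<t_0\le1$. For $t<t'<t_0$, submodularity gives
\[
J_t(K_t\cap K_{t'})+J_{t'}(K_t\cup K_{t'})\le J_t(K_t)+J_{t'}(K_{t'})-(t'-t)\int_{K_t\setminus K_{t'}}h .
\]
Hence $K_t\subset K_{t'}$.

Theorem \ref{t:reg} applies, with $\kappa=0$ and $f=h_1-th$. It gives stable hypersurfaces $T_t\subset\Om$ of uniformly bounded area, whose singular sets have zero capacity in $M\setminus\Sing S$. It also shows that the trace of $\ind_{K_t}$ is constant on each face and equals $1$ on $\Sigma$.

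For small $t$ the trace on $\Sigma'$ is $0$. Indeed $P(K_t)\le\FF(\Sigma)+Ct$, while by lower semicontinuity the part of $P(K_t)$ in $\hat\Om\setminus\Sigma'$ is at least $\FF(\Sigma)-o(1)$. Every curve from $\Sigma$ to $\Sigma'$ therefore meets $\overline{T_t}$. After decreasing $t_0$, we have $p\in\overline{T_t}$ for all $t\in(0,t_0)$.

\emph{Step 2: the speed of the family.} For each $m\ge1$, cover $\Sing S$ by finitely many balls $B_{r_l}(x_l)$, centered on it, with $\sum_lr_l^{n-3/2}\le1/m$. Let $\zeta_m$ be a Lipschitz cutoff which vanishes on these balls, equals $1$ outside their doubles, and satisfies $|\nabla\zeta_m|^2\le\sum_lr_l^{-2}\ind_{B_{2r_l}(x_l)}$.

Let $B$ range over the countable family consisting of $M$, all these doubled balls, and the balls $B_{1/m}(p)$. For almost every $t$, all the derivatives $\lambda_B(t)=\frac d{dt}|K_t\cap B|$ exist and are finite. Moreover $\int_0^{t_0}\lambda_B\le|B|$. Put $\sigma=1-\frac1{2(n+1)}$. By Jensen's inequality,
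\[
\int_0^{t_0}\sum_lr_l^{-2}\lambda_{B_{2r_l}(x_l)}^\sigma\,dt\le C\sum_lr_l^{n-3/2}\le\frac Cm,\qquad\int_0^{t_0}m^n\lambda_{B_{1/m}(p)}\,dt\le\frac Cm .
\]
By Fatou's lemma we can fix $t$ at which all the derivatives exist and
\begin{equation}\label{e:fatou}
\liminf_{m\to\infty}\sum_lr_l^{-2}\lambda_{B_{2r_l}(x_l)}(t)^\sigma=0,\qquad\liminf_{m\to\infty}m^n\lambda_{B_{1/m}(p)}(t)=0 .
\end{equation}

Write $T=T_t$. As $t'\downarrow t$ we have $K_{t'}\to K_t$. By Theorem \ref{t:almost} and Schauder estimates, over compact subsets of $T$ the hypersurface $T_{t'}$ is a normal graph, with nonnegative height tending smoothly to zero. The heights divided by $t'-t$ are locally bounded in $L^1$, since $\lambda_M(t)<\infty$. They solve linear equations converging to $\cJ\phi=-h$.

By elliptic estimates, a subsequence converges locally smoothly to a solution $\phi\ge0$ on $T$. As $h>0$ on $T$, we have $\phi>0$. Moreover
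\begin{equation}\label{e:vol}
\int_{T\cap B}\phi\le\lambda_B(t)
\end{equation}
for all $B$ in our family. Let $v=\phi^\sigma$. H\"older's inequality, \eqref{e:vol} and \eqref{e:fatou} give
\begin{equation}\label{e:wcap}
\liminf_{m\to\infty}\int_Tv\,|\nabla\zeta_m|^2=0 .
\end{equation}

\emph{Step 3: the speed is bounded below.} Since $q\ge-C$, we have $L\phi\le C\phi$, and hence $Lv\le Cv-c|\nabla v|^2/v$. Multiply by $(b-v)_+\psi^2$, where $b>0$ and $\psi\in\mathrm{Lip}_c(T)$. Integration by parts and Young's inequality give
\[
\int_{\{v<b\}}|\nabla v|^2\psi^2\le C\int_T(b-v)_+\,v\,\big(\psi^2+|\nabla\psi|^2\big).
\]
Take $\psi=\zeta_m\psi_i$, where the $\psi_i$ are the cutoffs provided by zero capacity on $\spt\zeta_m$. Let $i\to\infty$, and then let $m\to\infty$ along a subsequence realizing \eqref{e:wcap}. We obtain
\begin{equation}\label{e:cacc}
\int_{\{v<b\}}|\nabla v|^2\le Cb^2Y(b),\qquad Y(b):=\Ha^n(\{v<b\}).
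\end{equation}
Note that $Y(b)\to0$ as $b\to0$. By \eqref{e:wcap} and \eqref{e:cacc}, the functions $\zeta_m\psi_i\min\{v/b,1\}$ have arbitrarily small Dirichlet integral, if we choose $b$, $m$ and $i$ in this order. So $\Sing T$ has zero capacity in all of $M$, and Lemma \ref{l:sob} applies to $T$.

Using it for $(b-v)_+$, we get
\[
(b-b')^2\,Y(b')^{(n-1)/n}\le Cb^2Y(b)\qquad\text{for }0<b'<b.
\]
Iterating along the levels $\frac b2(1+2^{-j})$ gives $Y(b/2)=0$ once $b$ is small. Thus $\inf_T\phi>0$.

Since $p\in\overline T$, the density bound of Lemma \ref{l:sob} and \eqref{e:vol} give $\lambda_{B_{1/m}(p)}(t)\ge cm^{-n}$ for all $m$. This contradicts \eqref{e:fatou} and proves (i).

\emph{Step 4: proof of (ii).} Let $d>2\rho$ on the other faces. Let $x\in\overline\Gamma$, and let $r<\rho$ be small. By \eqref{e:dist}, each point of $\Om\cap B_r(x)$ has $d\le r$ or $d\ge2\rho-r$. So $K=B_r(x)\cap\{d\le r\}$ is a union of components of $\Om\cap B_r(x)$. Its trace is $1$ on the part of $\Sigma$ over $B_r(x)$, and $0$ on the other faces. Hence
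\[
0\le P(K)-\FF(\Sigma)\le Cr^n-\FF(\Gamma\cap B_r(x)).
\]

\emph{Step 5: proof of (iii).} If $\Om'\subset\Om$ and $K\subset\Om'$, then $P_\Sigma(K)$ computed in $\Om'$ is at least its value in $\Om$. So $\Sigma$ is contracting in $\Om'$.

Let $\Om'\supset\Om$. With $\rho$ as in Step 4, the set $\{d<2\rho\}$ and the function $d$ on it are the same for both chambers. For $K\subset\Om'$ of small volume, let $m(r)=|K\cap\{d>r\}|$. Let $p(r)$ be the part of $P_\Sigma(K)$ lying in $\{d>r\}$. For almost every $r<\rho$,
\[
\FF(\Sigma)\le P_\Sigma(K\cap\{d<r\})\le P_\Sigma(K)-p(r)+C|m'(r)| .
\]
If $P_\Sigma(K)<\FF(\Sigma)$, then $p\le C|m'|$ almost everywhere. The isoperimetric inequality in $M$ then gives $m^{n/(n+1)}\le C|m'|$. As $|K|$ is small, this forces $m(\rho)=0$. So $K\subset\{d\le\rho\}\subset\Om$, contradicting that $\Sigma$ is contracting in $\Om$.
\end{proof}

\end{document}
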